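\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\PP{{\mathbb P}}\def\CC{{\mathbb C}}\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}\def\FF{{\mathbb F}}\def\VV{{\mathbb V}}
\def\Aff{{\mathbb A}}\def\Gm{{\mathbb G}_m}\def\cO{{\mathcal O}}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Griffiths groups of weighted hypersurfaces]{On the Griffiths groups of weighted hypersurfaces of Calabi-Yau Hodge type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By work of Albano--Collino and Favero--Iliev--Katzarkov, a very general member of each of the three families of smooth Fano weighted complete intersections of Calabi-Yau type has a Griffiths group of infinite rank. We prove this for every weighted hypersurface of Calabi-Yau type of dimension at most five, with arbitrary weights and singularities, and for every cubic sevenfold of Calabi-Yau type. This covers all members of the three smooth families, and all quasi-smooth members of $3237$ of the $3284$ families of Fano hypersurfaces of Calabi-Yau type. We obtain the same conclusion for the associated noncommutative Calabi-Yau threefolds, and prove a conjecture of Favero, Iliev and Katzarkov on invariant Griffiths groups.
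\end{abstract}

\maketitle

\section{Introduction}

Algebraic cycles that can be deformed into one another are homologous, and the Griffiths group records how far the converse fails. Griffiths \cite{Gr} found an element of infinite order in this group for a very general quintic threefold, and Clemens \cite{Cl} proved that its rank is infinite. Voisin gave a second proof, based on Noether-Lefschetz loci \cite{V1}, and later treated the very general deformation of any non-rigid Calabi-Yau threefold \cite{V2}.

The middle cohomology of certain Fano varieties has the same shape as that of a Calabi-Yau threefold. Among smooth weighted complete intersections these are the cubic sevenfolds $X_3$, the quartic double fivefolds $X_4$, and the intersections $X_{2.3}\subseteq\PP^7$ of a quadric and a cubic. Albano and Collino \cite{AC} proved that a very general $X_3$ has a Griffiths group of infinite rank. Favero, Iliev and Katzarkov \cite{FIK} did the same for $X_4$ and $X_{2.3}$, and identified these groups with the Griffiths groups of noncommutative spaces.

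Their theorem has two restrictions. Its proof differentiates normal functions along the moduli space, and so gives no information on a prescribed member. Smoothness, in turn, excludes nearly all examples. There are $3284$ families of quasi-smooth Fano hypersurfaces of Calabi-Yau type, up to adding or removing pairs of quadratic variables: $3236$ families of fivefolds, the cubic sevenfolds, and $47$ further families of sevenfolds \cite{KlS,KrS}.

We say that a hypersurface $X\subseteq\PP(w_1,\dots,w_{2r+3})$ of degree $d>\max w_i$ is \emph{of Calabi-Yau type} if $\sum w_i=rd$ and the mixed Hodge structure $H^{2r+1}(X)$ has a nonzero class $\Omega$ of type $(r+2,r-1)$. The second condition is automatic if $X$ is quasi-smooth. Griffiths groups have rational coefficients throughout.

\begin{theorem}\label{main}
Let $X$ be a hypersurface of Calabi-Yau type, with arbitrary singularities. Suppose that $\dim X\le5$, or that $X$ is a cubic sevenfold.
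\begin{enumerate}
\item The Griffiths group of $r$-cycles of $X$, and that of any resolution of $X$, has countably infinite dimension.
\item So has $\Griff_r(X)^G$, for every finite group $G$ of automorphisms fixing $\Omega$.
\item If $X$ is quasi-smooth, the Griffiths group of the $3$-dimensional Calabi-Yau category of graded matrix factorizations of its equation has infinite dimension.
\end{enumerate}
Moreover, $\Griff_2(X_{2.3})$ has infinite dimension for every smooth $X_{2.3}$.
\end{theorem}

In particular $X$ may be rigid, or defined over $\QQ$. Part (2) proves the conjecture that closes \cite{FIK}. We do not treat the $47$ remaining families.

The proof has two halves. The first is a criterion for infinite rank on a fixed variety. As in Voisin's method, we start from an isolated point of a Noether-Lefschetz locus. We then find, $p$-adically close to it, further such points indexed by the $p$-power roots of unity, and separate their cycles by the Galois action. The models are Schoen's complex multiplication cycles \cite{Sc} and the computation of $p$-adic Abel-Jacobi invariants in Serre-Tate coordinates in \cite{BDP}. The second half reduces all weighted fivefolds to a short list by monomial changes of variables. These are the changes of phase of \cite{Wi}, in the language of Gorenstein cones \cite{BB,FK}. They create singularities, so singular hypersurfaces are needed even for the quasi-smooth case.

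In \S\ref{sec:bg} we set up the Abel-Jacobi invariant and the Hodge theory of singular hypersurfaces. The criterion is proved in \S\ref{sec:nl} and applied to the short list in \S\ref{sec:basic}. The reduction occupies \S\ref{sec:five}. In \S\ref{sec:cat} we pass to categories and group actions.

\section{Background}\label{sec:bg}

\subsection{Algebraic cycles and Griffiths groups}
For a complex variety $X$, possibly open or singular, $\Griff_n(X)$ is the space of $n$-cycles with zero class in Borel-Moore homology, modulo algebraic equivalence. It is countable. Chow groups also have rational coefficients.

Choose a prime $p$, let $\Lambda$ be the Witt ring of $\bar\FF_p$, put $K=\Lambda[1/p]$, and choose an isomorphism $\CC\cong\bar K$. Let $\Omega\in F^{n+2}H_c^{2n+1}(X,\CC)$. By the de Rham comparison theorem \cite{Be}, pairing with $\Omega$ maps $H^{BM}_{2n+1}(X,\QQ_p)(-n)$ to $B_{dR}$. The image $\Pi$ is a representation of an open subgroup of $\Gal(\bar K/K)$. The \'etale Abel-Jacobi map \cite[\S9]{Ja} induces
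\[
aj_\Omega:\Griff_n(X)\longrightarrow\varinjlim_{K'/K\text{ finite}}H^1(K',\Pi).
\]
It kills algebraically trivial cycles because the pull-back of $\Omega$ to a parameter curve $C$ lies in $F^2H^1(C)=0$.

\begin{definition}
The class $\Omega$ is \textbf{rich} if, for some $p$ and some $\CC\cong\bar K$, no open subgroup of $\Gal(\bar K/K)$ fixes the image of $aj_\Omega$ pointwise.
\end{definition}

Each single element is fixed by an open subgroup. Hence $\Griff_n(X)$ has infinite dimension if $X$ has a rich class.

\begin{lemma}\label{transfer}
Let $f:X_1\to X$ be a proper morphism, or a correspondence between smooth projective varieties. If $f^*\Omega$ is rich, so is $\Omega$. The converse holds if $f_*$ is onto $CH_n(X)$. Extension by zero from an open subset, and the Thom isomorphism of an orbifold line bundle, preserve richness in both directions.
\end{lemma}

\begin{proof}
The map $\Pi_1\to\Pi$ is injective, so the induced map on $\varinjlim H^1$ has finite-dimensional kernel. Suppose an open subgroup fixes this kernel and the image of $x$. Then $\sigma\mapsto\sigma x-x$ is a homomorphism with finite image, hence zero. This proves the first claim. If $f_*$ is onto, homologically trivial cycles on $X_1$ give all those on $X$ up to a finite-dimensional space, which proves the converse. The same arguments apply to the two flat pull-backs, which are onto on Chow groups.
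\end{proof}

If $\dim X=2n+1$, let $\Theta(X)$ be the part of type $(n+2,n-1)$ in Deligne's bigrading of $H_c^{2n+1}(X,\CC)$. It has maximal weight, so it injects into the cohomology of any partial compactification or resolution.

\subsection{Hypersurfaces of Calabi-Yau type}
We need these over a base $B$ which is a point or $\PP^1$. Take variables $x_1,\dots,x_k$ with rational \emph{weights} $0<q_i<1$, whose sum is an integer $r$. Over a point, put $E=\Aff^k$ and $\omega=dx_1\cdots dx_k$. Over $\PP^1$, add variables $z_1,z_2$ of weight $0$ and a second grading, the \emph{degree}, with
\[
\deg z_j=m_j>0,\qquad \deg x_i=-l_i\in\QQ,\qquad \sum l_i=m_1+m_2,
\]
where $m_1,m_2$ are coprime integers. Let $E$ be the quotient of $(\Aff^2\setminus0)\times\Aff^k$ by this grading, and $\omega=(m_1z_1dz_2-m_2z_2dz_1)\,dx_1\cdots dx_k$. This orbifold is a finite quotient of a vector bundle over $\PP^1$, so Hodge theory applies to it by taking invariants.

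\begin{definition}
Suppose that $m:=\dim E=2r+3$. A \textbf{potential of index $r$} is a nonzero polynomial $W$ of weight $1$ and degree $0$, not divisible by $z_1$ or $z_2$.
\end{definition}

It defines a hypersurface $X$ of dimension $2r+1$ in the weighted projectivization $M\to B$ of $E$. Put $U=\{W\ne0\}\subseteq E$. Then $H^*(U)=H^*(M\setminus X)\otimes H^*(\Gm)$, and $M$ has no odd cohomology. So a twist of the dual of $H^{2r+1}(X)$ is a quotient of $H^m(U)$, and
\begin{equation}\label{bound}
\dim\Theta(X)\le\dim F^{r+4}H^m(U).
\end{equation}

We use the following facts on the order of poles.

\smallskip
(P1) $F^aH^*(U)$ lies in the image of the hypercohomology of the complex with terms $W^{-(i-a+1)}\Omega_E^i$, $i\ge a$ \cite{DD,Sa}. Only forms invariant under the tori acting on $U$ contribute.

(P2) If $E$ is affine, the numerator of a top form with pole order $j$ in (P1) can be taken to vanish on every component of $\operatorname{Sing}\{W=0\}$ of codimension $<2j$ in $E$ \cite[Theorem E]{MP}.

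(P3) Let $H=\{u=0\}$, where $u$ is one of the $x_i$, and suppose that $W$ and $W|_H$ are reduced. Then (P1) holds for $H^*(U,U\cap H)$, with forms that restrict to zero on $H$.
\smallskip

To see (P3), note that the relative cohomology is computed by the mixed Hodge module $\mathcal N=\cO[W^{-1}]\oplus\bigoplus_j\cO_H[W^{-1}]\partial_u^j\delta_H$. Let $P_i\mathcal N$ allow poles of order $i+1$ in the first summand, and of order $i-j$ in the summands with $j<i$. Off the singular loci of $\{W=0\}$ and $\{W=u=0\}$ this is the Hodge filtration, by the K\"unneth formula. The quotient $\mathcal N/P_i\mathcal N$ has no sections supported on those loci. Hence $F_i\mathcal N\subseteq P_i\mathcal N$ everywhere.

\begin{lemma}\label{top}
The spaces $F^{r+4}H^m(U)$ and, in the situation of \emph{(P3)}, $F^{r+4}H^m(U,U\cap H)$ lie in the span of $\omega/W^r$. Thus $\dim\Theta(X)\le1$. If $B$ is a point and $\Theta(X)\ne0$, then $\operatorname{Sing}\{W=0\}$ has codimension at least $2r$ in $E$.
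\end{lemma}

\begin{proof}
The term of degree $m-j$ in (P1) has pole order $r-j$. For $j>0$ a nonzero $(m-j)$-form has weight $>r-j$. So $\omega/W^r$ spans the invariant part of the complex. The rest follows from \eqref{bound} and (P2).
\end{proof}

We call $W$ \emph{rich} if $\Theta(X)$ is spanned by a rich class.

\begin{remark}\label{fano}
The same count gives $\Theta(X)=0$ if $E=\Aff^{2r+3}$ has weights $q_i\ge0$ with $\sum q_i>r$. Also $\Theta(X)=0$ if $B$ is a point and a variable is missing from $W$: then $X$ is a cone, and $H^{2r+1}(X)=0$ by the weak Lefschetz theorem for its base.
\end{remark}

\begin{lemma}\label{restrict}
Let $r\ge2$ and write $W=W_0+uW_1+\cdots$ with $W_0\ne0$. If $B=\PP^1$, assume that the variables other than $u$ have weight $\le\frac12$. Suppose that $\xi W_0=0$ implies $\xi W_1=0$, for all vector fields $\xi$ on $H$ with the weight and degree of $u/W$. Then $\Theta(X)$ restricts to zero on $X\cap H$.
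\end{lemma}

\begin{proof}
By duality and Hodge symmetry, it suffices to show that the Gysin map to $H^m(U)$ kills $F^{r+3}H^{m-2}(U\cap H)$. By (P1), such a class is represented by a closed form $\iota_\xi\omega'/W_0^{r-1}$, where $\omega=du\wedge\omega'$. (If $B=\PP^1$, the assumption on weights excludes invariant terms of lower degree.) As $\xi$ has negative weight it is divergence free, so $\xi W_0=0$. Then $\xi W=u\,\xi W_1=0$, the higher terms vanishing by weight. Our class is therefore, up to sign, the residue of the closed form $\iota_\xi\omega/(uW^{r-1})$.
\end{proof}

\begin{lemma}\label{susp}
Let $u,y$ be new variables with weights of sum $1$ and opposite degrees. The hypersurface $X'$ of the potential $W+uy$ satisfies $\Theta(X')\cong\Theta(X)$, and $W+uy$ is rich if and only if $W$ is.
\end{lemma}

\begin{proof}
The part $y\neq0$ of $X'$ is a finite quotient of a vector bundle over $B$. It has Tate cohomology and $CH_{r+1}=0$. The part $y=0$, with the section $x=0$ removed, is an orbifold line bundle over $X$. Apply Lemma \ref{transfer}.
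\end{proof}

\section{Linear systems, Noether-Lefschetz loci, and $p$-adic invariants}\label{sec:nl}

\subsection{Three conditions}
Let $X$ be smooth and projective of dimension $2n+1$, and $\Omega\in F^{n+2}H^{2n+1}(X)$. Consider a base point free linear system on $X$, and a dense open set $P$ of smooth members $Y_s$, with $\Omega|_{Y_s}=0$. We assume:

\smallskip
{\bf (N)} \emph{The general member of some divisorial component of the discriminant has a single singular point, which is a node.}
\smallskip

Let $\delta\in H^{2n}(Y_s)$ be the vanishing cycle and $\VV_0$ the local system spanned by its orbit. It is the only irreducible constituent on which the reflection in $\delta$ acts nontrivially, so it is a subvariation of Hodge structure.

\smallskip
{\bf (C)} \emph{For very general $s$, $\delta$ is supported in codimension $n-1$ on $Y_s$.}
\smallskip

Then the same holds for $\VV_0$. After a Tate twist, which we make from now on, its Hodge types are $(2,0),(1,1),(0,2)$. Lift $\Omega$ locally to a section $\tilde\Omega$ of $F^{n+2}H^{2n+1}(X,Y_s)$. The projection of $\nabla\tilde\Omega$ to $\VV_0$ is independent of the lift. It is a closed $1$-form $\theta$ with values in $F^2\VV_0$.

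\smallskip
{\bf (L)} \emph{The map $\theta:T_P\to F^2\VV_0$ is nonzero and generically onto.}
\smallskip

For smooth hyperplane sections, conditions of this kind appear in \cite{V1,AC,IM}.

\subsection{Monodromy}
Let $\mathfrak g$ be the Lie algebra of the algebraic monodromy group of $\VV_0$. It is semisimple.

\begin{lemma}
On a finite cover of $P$, the space $V=\QQ\delta+\mathfrak g\delta$ underlies a subvariation $\VV$ with monodromy dense in $O(V)$, and $h:=h^{2,0}(\VV)>0$.
\end{lemma}

\begin{proof}
If $\mathfrak g\delta=0$, the monodromy is finite, so it preserves the Hodge decomposition. Then $\delta$ and its translates have type $(1,1)$, contrary to (L).

Conjugating by the reflection gives $\mathfrak g=\mathfrak g_\delta\oplus(\delta\wedge\mathfrak g\delta)$, where $\mathfrak g_\delta$ kills $\delta$. So $V$ is stable under $\mathfrak g$ and the reflection. A stable subspace either contains $\delta$ or is orthogonal to it. By semisimplicity $V$ is therefore irreducible, hence nondegenerate. The elements $\delta\wedge v$ with $v\in\mathfrak g\delta$ generate $\mathfrak{so}(V)$, acting trivially on $V^\perp$. Thus $V$ is an isotypic component for $\mathfrak g$, and we take the cover defined by its stabilizer. Finally $h>0$ because the monodromy is infinite.
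\end{proof}

Project $\theta$ to $\VV$, and replace the linear system by a general subsystem of dimension $h$. This preserves (N) and the monodromy. After shrinking $P$, the map $\theta:T_P\to F^2\VV$ is bijective. We pass to the finite cover without changing notation.

We use the Ax-Schanuel theorem \cite[Theorem A]{BCFN} in the following form. If a flat lift of an analytic curve $Z\subseteq P$ to the bundle of orthogonal frames of $\VV$ lies in an algebraic subvariety of dimension $\le\dim SO(V)$, then $Z$ lies in an algebraic subvariety whose algebraic monodromy group does not contain $SO(V)$. Its use for producing Hodge classes goes back to \cite{ES,KU}.

\begin{lemma}\label{AS}
If $Z$ passes through a very general point of $P$, its flat lift lies in no subvariety of the frame bundle of codimension $\ge h$.
\end{lemma}

\begin{proof}
Otherwise $Z$ lies in a subvariety $Z'\neq P$ with smaller monodromy. Then $h\ge2$, so $\dim V\ge5$ and $\mathfrak{so}(V)$ is simple. At a very general point of a family, the connected monodromy group is a normal subgroup of the Mumford-Tate group \cite{An}. Hence $\VV$ has finite monodromy on $Z'$. Passing to a cover of its smooth part, we may assume that $\VV$ is constant there, with fibre $V_s$.

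Relative cohomology gives an extension of a constant Hodge structure $T\ni\Omega$ by $\VV$. On $Z'$ its class is a morphism $T\otimes V_s^*\to H^1(Z')$ of mixed Hodge structures. The Mumford-Tate group of $T\oplus V_s$ contains $1\times SO(V)$, so the image has the form $T'\otimes V_s^*$. If nonzero, this has level at least $2$, which is impossible in $H^1(Z')$. So the extension has trivial monodromy on $Z'$, and is constant by the theorem of the fixed part. Then $\theta$ vanishes on $Z'$, a contradiction.
\end{proof}

\subsection{A point of the Noether-Lefschetz locus}
For $\mu\in F^1V_s$ put $Q_\mu(v,w)=\langle\mu,\nabla_v\theta(w)\rangle$. This form on $T_sP$ is symmetric since $\theta$ is closed. In a flat trivialization, the projection $F^1\VV\to V_\CC$ is \'etale at $(s,\mu)$ exactly when $Q_\mu$ is nondegenerate.

Suppose this holds at $(s_0,\lambda)$, and let $e\in V_\CC$. The condition $\lambda+\tau e\in F^1$ on flat sections defines a curve $s(\tau)$ through $s_0$. Differentiating $\langle\lambda+\tau e,\theta\rangle=0$ gives
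\begin{equation}\label{psi}
\psi(\tau):=\langle e,\theta(ds/d\tau)\rangle=-Q_{\lambda+\tau e}^{-1}(\bar e,\bar e),\qquad \bar e=\langle e,\theta\rangle\in T^*P.
\end{equation}

\begin{lemma}\label{point}
In any dense open subset of $P$ there is a point $s_0$ with a rational class $\lambda\in F^1V_{s_0}$ such that $Q_\lambda$ is nondegenerate, and $\psi$ is nonconstant for every $e\notin F^1$ with $\langle e,e\rangle=\langle\lambda,e\rangle=0$.
\end{lemma}

\begin{proof}
If $F^1\VV\to V_\CC$ were nowhere \'etale, a very general fibre would give a curve along which a flat non-isotropic vector stays in $F^1$. That is a condition of codimension $h$ on frames, contradicting Lemma \ref{AS}.

The triples $(s,\lambda,e)$ as in the statement, with $\lambda$ complex and $\psi$ constant, form a constructible set, because the derivatives of $\psi$ at $0$ are algebraic functions of the triple. Suppose that this set dominates $F^1\VV$. Take a triple in it with $s$ very general and $\langle\lambda,\lambda\rangle\neq0$. In the $SO(V)$-orbit of $(\lambda,e)$, the condition that $\mu=\lambda+\tau e\in F^1$ for some $\tau$ has codimension $h-1$. For fixed $\mu$, the isotropic cone in $\mu^\perp$ maps onto $V_\CC/F^1$, as it contains an isotropic subspace opposite to $F^2$. So prescribing the value of \eqref{psi} is one further condition. This again contradicts Lemma \ref{AS}.

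Thus all pairs in a dense Zariski open subset of $F^1\VV$ have the required properties. We conclude by Green's density argument. Since $Q_\mu$ depends only on $\mu^{1,1}$, it is nondegenerate for some real $\mu$. Near that point $F^1\VV$ is identified with an open set of $V_\CC$ meeting $V_{\mathbb R}$, whose rational points lie in no proper analytic subset.
\end{proof}

By (C), over an \'etale neighbourhood of a general point of $P$ there is a smooth projective family $D_s\to Y_s$ such that the Gysin image of $H^2(D_s)$ contains $V_s$. We choose $s_0$ there. We identify $\VV$ with its lift to $H^2(D_s)$ orthogonal to the kernel of the Gysin map, for the polarization given by an ample class. After scaling, $\lambda=c_1(L)$ for a line bundle $L$ on $D_{s_0}$.

\subsection{The choice of a prime}
Spread all the data out over a smooth finitely generated $\ZZ$-algebra $R\subseteq\CC$. After localizing, everything has good reduction, the Hodge bundles are locally free, those of $\VV$ are direct summands, and $Q_\lambda$ is invertible.

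Let $C\subseteq P$ be the preimage of a general line through $s_0$. On $C$ the system $\VV$ is absolutely irreducible. It is ramified at a puncture given by (N), while its complement in $H^{2n}(Y_s)$ is not. This property characterizes $\VV$, and matches its realizations as follows.

\begin{itemize}
\item The $\ell$-adic Riemann-Hilbert functor \cite{DLLZ} carries $\VV_\ell$ to $\VV_{dR}$, since it carries the complement to a connection that extends across the puncture. So $V_{s_0,\ell}$ has three distinct Hodge-Tate weights.
\item Over a finite residue field of $R$, the $\ell$-adic and crystalline versions of $H^{2n}(Y_s)$ have the same rational Frobenius polynomials, by Katz-Messing. The Langlands correspondence \cite{La}, \cite[Theorem 4.2.2]{Ab} matches their irreducible constituents, preserving ranks, Frobenius polynomials and ramified places. So $\VV_{dR}$ is stable under the crystalline Frobenius $\varphi$ and has the same Frobenius polynomials as $\VV_\ell$. These are rational, as their conjugates also belong to a ramified constituent.
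\end{itemize}

The next argument is that of Serre and Ogus for ordinary reduction; see \cite{BZ}.

\begin{lemma}\label{prime}
There is a point $R\to\FF_p$ at which Frobenius on $V_{s_0}$ has a $p$-adic unit as an eigenvalue.
\end{lemma}

\begin{proof}
Let $b=\dim V$ and $\ell>2b$. Enlarge $R$ so that $\pi_1(\operatorname{Spec}R)$ acts trivially on a lattice in $V_{s_0,\ell}(1)$ modulo $\ell$. At an $\FF_p$-point, the eigenvalues on $V_{s_0}\subseteq H^2(D_{s_0})$ are algebraic integers of absolute value $p$. If none is a unit, the trace on $V_{s_0,\ell}(1)$ is an integer in $[-b,b]$ congruent to $b$ modulo $\ell$, hence equal to $b$. If this always happened, $V_{s_0,\ell}(1)$ would be unipotent by Chebotarev's theorem. Its Hodge-Tate weights exclude this.
\end{proof}

Lift this point to an embedding $R\subseteq\ZZ_p$, and extend it to $\CC\cong\bar K$. Let $D_0$ be the reduction of $D_{s_0}$ over $\bar\FF_p$. Its crystalline cohomology is the space of flat sections on the residue polydisc of $s_0$. By Lemma \ref{prime}, $V_{s_0}$ contains a nonzero class $e$ coming from $H^2_{\text{\'et}}(D_0,\ZZ_p)$. It is an integral flat section with $\varphi e=e$. Comparing slopes gives $\langle e,e\rangle=\langle\lambda,e\rangle=0$, and weak admissibility gives $e\notin F^1$. So $\psi$ is nonconstant.

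\subsection{Cycles indexed by roots of unity}

\begin{lemma}\label{integral}
In the parameter $t=\exp\tau$, the curve $s$ is defined over $\Lambda[[t-1]]$.
\end{lemma}

\begin{proof}
Let $s$ be any curve through $s_0$ over $\Lambda[t]/(t-1)^j$, and let $\mathcal I=(t-1)\cO$ on the $p$-adic completion of $D_s$. In $H^2_{\text{\'et}}(1+\mathcal I)$ we have the obstruction to extending $L$, and the image of $e$ under the map $\ZZ_p\to1+\mathcal I$, $a\mapsto t^a$. After inverting $p$, and with a suitable sign for the obstruction, the logarithm of their product is the component of the flat section $\lambda+e\log t$ in $H^2(D_s,\cO)$.

We construct $s$ inductively so that this product is trivial. Extend $s$ arbitrarily to the next order. The product then comes from $o\,(t-1)^j$, with $o$ in the free $\Lambda$-module $H^2(D_{s_0},\cO)$. Its logarithm shows that $o$ lies in the direct summand $V^{0,2}_{s_0}$. Changing $s$ by $v(t-1)^j$ changes $o$ by $\pm Q_\lambda(v,\cdot)$. As $Q_\lambda$ is invertible over $\Lambda$, we can make $o=0$.
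\end{proof}

Let $\zeta$ be a root of unity of $p$-power order. As $\log\zeta=0$, the class $\lambda$ lies in $F^1$ at $s(\zeta)$. A line bundle on the special fibre whose crystalline class lies in $F^1$ has a power that lifts \cite[Theorem 3.8]{BO}. So $\lambda$ is the class of a $\QQ$-divisor on $D_{s(\zeta)}$. Let $Z_\zeta$ be its image in $X$. It is homologically trivial, since vanishing cycles map to zero in $X$.

\begin{theorem}\label{criterion}
Under \emph{(N)}, \emph{(C)} and \emph{(L)}, the class $\Omega$ is rich.
\end{theorem}

\begin{proof}
Lift $\lambda$ to a Frobenius invariant flat section $\tilde\lambda$ of $H^{2n+1}(X\setminus Y_s)(n+1)$ on the residue polydisc. This is possible because isocrystals over $\bar\FF_p$ are semisimple. Put
\[
w(t)=\langle\tilde\lambda,\tilde\Omega(s(t))\rangle\in K[[t-1]].
\]
This converges on the open unit disc. Since $\lambda+e\log t$ is orthogonal to $\theta$,
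\begin{equation}\label{dw}
dw=\pm\langle\lambda,\theta\rangle=\mp\,\psi\,\log t\,\frac{dt}t .
\end{equation}

The class $aj_\Omega(Z_\zeta)$ is an extension obtained from $H^{2n+1}(X\setminus Y_{s(\zeta)})$ by pull-back and push-out. By the crystalline comparison theorem \cite{Ya} it equals $\pm\exp(x_\zeta)$. Here $\exp$ is the exponential of \cite{BK}, and $x_\zeta$ is the difference between $\tilde\lambda$ and a lift of $\lambda$ in $F^0$. The latter is orthogonal to $\tilde\Omega$, so $\langle x_\zeta,\Omega\rangle=w(\zeta)$. The kernel of $\exp$ comes from $D_{cris}(\Pi)^{\varphi=1}$, on which $\Omega$ takes values in $K$.

Suppose that an open subgroup fixes every $aj_\Omega(Z_\zeta)$. For $\sigma$ in it we get $\sigma w(\zeta)-w(\zeta)\in K$. This difference has trace zero, so it vanishes. Thus $w(\zeta^a)=w(\zeta)$ for all $\zeta$ and all $a$ in an open subgroup $A\subseteq\ZZ_p^\times$.

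By Lemma \ref{integral}, $\psi$ is a power series in $t-1$ with bounded coefficients. So $\psi=\int t^x\,d\nu(x)$ for a bounded measure $\nu$ on $\ZZ_p$. Integrating \eqref{dw} by means of
\[
\int_1^t t^x\log t\,\frac{dt}t=\frac{t^x\log t}x-\frac{t^x-1}{x^2}
\]
gives $w(\zeta)-w(1)=\pm\int(\zeta^x-1)x^{-2}\,d\nu(x)$. The functions $\zeta^x-1$ span the locally constant functions vanishing at $0$. Hence $x^{-2}\nu$ is $A$-invariant on each $p^j\ZZ_p^\times$. There are no nonzero bounded $p$-adic Haar measures, so $\nu$ is supported at $0$. Then $\psi$ is constant, a contradiction.
\end{proof}

\section{The Griffiths groups of the basic hypersurfaces}\label{sec:basic}

We apply Theorem \ref{criterion} to linear systems on singular varieties. It is understood that we resolve the variety and the rational map $\phi$ of the system, without changing the open set $X^\circ$ below.

\begin{lemma}\label{node}
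Suppose that $\phi$ is a finite morphism from a smooth open set $X^\circ$ onto a locally closed set. Suppose that a member has a node at $x\in X^\circ$, and that nearby nodes of nearby members are alone in their fibres of $\phi|_{X^\circ}$. Then \emph{(N)} holds.
\end{lemma}

\begin{proof}
The members with a node $x'$ near $x$ form a germ of divisor with conormal direction $\phi(x')$. By Sard's theorem, $\phi$ maps every singular point of a general such member to that direction. By properness, the resolution has no new points over $\phi(X^\circ)$.
\end{proof}

\subsection{Threefolds}

\begin{proposition}\label{three}
Let $T$ be a normal projective threefold with a nonzero rational $3$-form that vanishes along no divisor. Then every nonzero holomorphic $3$-form $\Omega$ on a resolution of $T$ is rich.
\end{proposition}

\begin{proof}
The ratio of $\Omega$ to the given form is regular on $T$, hence constant. Take a complete, sufficiently ample linear system on $T$. Then (N) holds by Lemma \ref{node}, and (C) is empty. At $Y=\{f=0\}$, the class $\theta(f')$ is, up to sign, the projection of $\operatorname{Res}_Y(f'\Omega/f)$. A $2$-form in $\VV_0$ is killed by the Gysin map, so it is the residue of a $3$-form with a simple pole along $Y$. As $\Omega$ has no zeros on $T$, that form is some $f'\Omega/f$. So $\theta$ is onto. On a smoothing $\sum x_i^2=\varepsilon$ of the node, the period over $\delta$ is asymptotic to a nonzero multiple of $f'(0)\sqrt\varepsilon$. This proves (L).
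\end{proof}

\begin{remark}\label{adj}
Such threefolds arise as follows. Let a torus containing a positive grading act diagonally on an affine space, preserving a reduced complete intersection and its residue form. On the normalization of a component that form has no zeros, by adjunction. It descends to a projective geometric quotient, and still has no zeros there by the Hurwitz formula. By Lemma \ref{top}, \emph{every potential of index $1$ over a point with $\Theta(X)\ne0$ is therefore rich.}
\end{remark}

\subsection{Graphs}
Let $W$ be an irreducible potential of index $r\ge2$, and $0\ne\Omega\in\Theta(X)$. Fix a variable $u$. Let $g$ run through the polynomials in the other variables with the weight and degree of $u$. Put $H=\{u=g\}$, $Y=X\cap H$ and $W_g=W|_{u=g}$.

\begin{proposition}\label{graph}
Suppose that Lemma \ref{node} applies to this system, with $X^\circ$ in the smooth part of $M$. Suppose that for general $g$ the polynomial $W_g$ is reduced, $\Omega|_Y=0$, and
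\begin{equation}\label{span}
F^{r+3}H^{m-1}(U\cap H)\subseteq\{[g'\omega'/W_g^r]\},
\end{equation}
where $g'$ runs through the same space as $g$. Then \emph{(L)} holds. If $B$ is a point, \eqref{span} is automatic.
\end{proposition}

\begin{proof}
The last claim is (P1). We first show that $\Omega$ has nonzero image in $H_{2r+1}(X)=H_X^{2r+3}(M)$. Its product with $[X]$ vanishes because $H^{2r+3}(M)=0$. If $B=\PP^1$, its product with a general fibre vanishes too, because $F^{r+3}H^{m-2}(U_b)=0$ by (P1). So $\Omega$ is a nonzero primitive class in the intersection cohomology of $X$. The Hodge-Riemann relations give $\int\Omega\wedge\bar\Omega\ne0$, as required.

Lift $\Omega$ to $\tilde\Omega\in F^{r+2}H^{2r+1}(X,Y)$. Up to twists there are morphisms of mixed Hodge structures
\[
H^{2r+1}(X,Y)\longrightarrow H_X^{2r+3}(M,H)\longleftarrow H^m(U,U\cap H).
\]
The cokernel of the second has type $(r+1,r+1)$. By Lemma \ref{top} and strictness, the image of $\tilde\Omega$ is that of $c\,\omega/W^r$. By the first paragraph, $c$ is nonzero and independent of $g$. So on $X^\circ$ the class $\tilde\Omega$ is the residue of $c\,\omega/W^r$. The vanishing cycle and its translates $\delta'$ lie in $Y^\circ=Y\cap X^\circ$ and bound in $X^\circ$. Differentiating, we find, up to a nonzero constant,
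\[
\langle\theta(g'),\delta'\rangle=\int_{\text{tube}(\delta')}\frac{g'\omega'}{W_g^r}.
\]
Near a node in $2r+1$ variables, the integral for $\delta$ is again asymptotic to a nonzero multiple of $g'(0)\sqrt\varepsilon$. Hence $\theta\ne0$.

A class $\beta\in F^2\VV_0$ lifts to $F^{r+1}H_c^{2r}(Y^\circ)$. Its image in $H_Y^{2r+2}(H)$ comes from $F^{r+3}H^{m-1}(U\cap H)$, as $H$ has Tate cohomology. By \eqref{span}, $\beta$ has the same periods as some $\theta(g')$. So $\theta$ is onto.
\end{proof}

\subsection{Two double covers}

\begin{theorem}\label{double}
Let $W=u^2-f$ be a potential over a point, with weights $(\frac14^6,\frac12)$ or $(\frac16^3,\frac13^3,\frac12)$. If $\Theta(X)\ne0$, then $W$ is rich.
\end{theorem}

Here and below, exponents denote repetition of a weight.

\begin{proof}
By Lemma \ref{top}, $W$ is irreducible. We use the graphs $u=g$. The general $W_g=g^2-f$ is irreducible by Bertini's theorem. Its degree is less than the sum of the weights, so the fourfold $Y$ is uniruled, and (C) follows from \cite{BS}. Lemma \ref{restrict}, in the coordinate $u-g$, gives $\Omega|_Y=0$, because there are no vector fields of weight $-\frac12$ on $H$.

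The map $\phi$ is birational, so it remains to find a node at a general point. In the first case $g$ is an arbitrary quadric and this is clear. In the second, let $a_i$ and $b_i$ be the variables of weights $\frac16$ and $\frac13$, and set $a_1=1$. The system contains $1,a_i,b_j,u$ and $a_ib_j$. If $\sqrt f$ were affine-linear in $b$, then $f$ would have a square factor or be independent of $b$. This is excluded by Lemma \ref{top} and Remark \ref{fano}. So we may assume $\partial^2\sqrt f/\partial b_1^2\ne0$. Then $\sqrt f+N(a_2b_2+a_3b_3)$ has nondegenerate Hessian for large $N$, and subtracting its $1$-jet gives a node. Now apply Proposition \ref{graph} and Theorem \ref{criterion}.
\end{proof}

\subsection{Cubic sevenfolds and potentials over a line}
Write $J=\diag(e^{2\pi iq_j})$, and let $d$ be its order. Call a potential over $\PP^1$ \emph{basic} if its weights are
\begin{equation}\label{six}
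(\tfrac13^6),\qquad(\tfrac14^4,\tfrac12^2)\qquad\text{or}\qquad(\tfrac16^2,\tfrac13^2,\tfrac12^2),
\end{equation}
and the coset $\diag(e^{2\pi il_j})\langle J\rangle$ contains an element $\gamma$ of one of the following kinds.
\begin{enumerate}
\item[(a)] $\gamma=1$.
\item[(b)] $d=4$ and $\gamma=\diag(1,1,-1,-1,-1,-1)$.
\item[(c)] $d=3$, $\gamma=\diag(\zeta,\zeta,\zeta^2,\zeta^2,1,1)$ with $\zeta$ of order $3$, and $W$ has degree at least $2$ in each $x_j$.
\end{enumerate}

Let $W$ be basic, or a cubic in nine variables; in the latter case put $\gamma=1$. Form $W+uy$, with $y$ of weight $1/d$, and consider the graphs $u=g$, so that $W_g=W+yg$. If $B=\PP^1$ and $\gamma=\diag(e^{2\pi il_j})J^{-a}$, we take $\deg u\gg0$ congruent to $a/d$ modulo $\ZZ$.

The open set $yz_1z_2\ne0$ of the hypersurface is then $\Gm\times\Aff^6/\langle\gamma\rangle$, with a coordinate $t$ on $\Gm$. For the cubic, the open set $y\ne0$ is $\Aff^9$. There the system is spanned by $W$ and the $\gamma$-invariant monomials in $x$ of weight $<1$. Their coefficients run through long strings of consecutive powers of $t$, and so have arbitrary $2$-jets at a point.

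\begin{lemma}
Lemma \ref{node} applies to this system.
\end{lemma}

\begin{proof}
If $\gamma=1$, then $\phi$ is an embedding on the open set. The system contains every monomial of ordinary degree $\le2$, except the products of two variables of weight $\frac12$. So it contains a function with nondegenerate Hessian. Adding a large multiple of it to $W$ and correcting the $1$-jet gives a node.

In case (b), call the variables $c_1,c_2,a_1,a_2,b_1,b_2$. Where $a_1\ne0$, the functions $t$, $c_i$, $a_1^2$, $a_1a_2$, $a_1b_i$ are coordinates on the quotient, so $\phi$ is an embedding. In these coordinates $ta_1b_1+a_2b_2+a_1^2c_1+c_2^2$ has nondegenerate Hessian along $a_2=0$. We conclude as before.

In case (c), call the variables $a_1,a_2,b_1,b_2,c_1,c_2$. Put $\eta=a_1^3$, $\rho=a_1b_1$, $\alpha=a_2/a_1$ and $\beta=b_2/b_1$. Since $W$ is $\gamma$-invariant,
\[
W=\eta f_1(t,\alpha)+\eta^{-1}\rho^3f_2(t,\beta)+\rho f_3(t,\alpha,\beta,c)+f_0(t,c),\qquad f_1f_2\ne0 .
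\]
Where $\rho f_1f_2\ne0$, the map $\phi$ is the finite double cover $(t,c,\rho,\alpha,\beta,W)$ followed by an embedding. A singular point of a graph satisfies $\partial_\eta W=0$, so it is alone in its fibre. Eliminating $\eta$ by this nondegenerate equation leaves $2\sqrt{\rho^3f_1f_2}+\rho f_3+f_0$, whose second derivative in $\rho$ is nonzero. Correct its $1$-jet using $1,t,c_i,\rho,\rho\alpha,\rho\beta$. Then add a large multiple of
\[
(t-t^0)^2+\sum(c_i-c_i^0)^2+\rho(\alpha-\alpha^0)(\beta-\beta^0),
\]
whose Hessian has kernel $\partial_\rho$. The result is a node.
\end{proof}

\begin{lemma}
Condition \emph{(C)} holds.
\end{lemma}

\begin{proof}
Here $n=r+1$, where $r$ is the index of $W$. The cycle $\delta$ has compact support in $Y^\circ$. So it suffices to show that the diagonal of $Y^\circ$ is rationally equivalent to a cycle on $Y^\circ\times Z$, with $Z$ of codimension $r$. By the decomposition of the diagonal \cite{BS,Pa}, this follows if $CH_i(Y^\circ)=0$ for $i<r$.

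A smooth cubic eightfold has $CH_i=\QQ$ for $i\le2$ \cite{Ot}. This gives the decomposition for a general affine cubic eightfold, and by specialization for ours.

If $W$ is basic, it suffices to show $CH_0=CH_1=0$ for each geometric fibre $\{W_g=0\}\subseteq\Aff^6$. For $d=3$ this holds because every cubic in $\PP^6$, singular or not, has $CH_0=CH_1=\QQ$ \cite{ELV}. Otherwise, after a linear change, $W_g=x_6f+f'$, where $x_6$ has weight $\frac12$ and $f,f'$ are polynomials in $x_1,\dots,x_5$ of weights $\le\frac12$ and $\le1$. The fibre is the union of an open subset of $\Aff^5$ and of $\{f=f'=0\}\times\Aff^1$. For general $f,f'$, the locus $\{f=f'=0\}$ is an affine open subset of a smooth quartic threefold or of a quasi-smooth sextic in $\PP(1,1,1,2,2)$. Both are rationally connected \cite{Zh}, so its points have class zero. Any point on any such locus is a specialization of a point on a general one.
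\end{proof}

\begin{theorem}\label{basic}
Let $W$ be a basic potential over $\PP^1$, or a cubic in nine variables. If $\Theta(X)\ne0$, then $W$ is rich.
\end{theorem}

\begin{proof}
By Lemma \ref{susp} and Theorem \ref{criterion}, it remains to check the other hypotheses of Proposition \ref{graph} for $W+uy$. The general $W_g$ is reduced by Bertini's theorem.

Let $\xi$ be as in Lemma \ref{restrict}, with $\xi W_g=0$. We must show that the constant $\xi y$ is zero. If not, $\partial_yW_g$ vanishes wherever all the $\partial W_g/\partial x_j$ do, and then so does $W_g$ by Euler's formula. But a general perturbation of a nodal $W_g$ has a critical point on $y=1$ with nonzero critical value. Hence $\Omega|_Y=0$.

For $B=\PP^1$, the invariant complex (P1) governing \eqref{span} has two terms: the top forms and the sheaf of vector fields $\xi$. The latter is a sum of line bundles on $B$. The one spanned by $\partial_y$ is trivial, and those spanned by the fields $x^ay^j\partial/\partial x_i$ have large degree. So it has no $H^1$, and \eqref{span} follows.
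\end{proof}

\section{The Griffiths group of a weighted fivefold}\label{sec:five}

Let $W=\sum c_ax^a$ be a potential of index $2$ over a point, with weight vector $q$ of denominator $d$, and $0\ne\Omega\in\Theta(X)$. We show by induction on $d$ that $W$ is rich. It is irreducible by Lemma \ref{top}.

\subsection{Passing to the torus}
Suppose that the quadratic part of $W$ has rank at least $2$. By the graded splitting lemma, $W=W'+x_6x_7$ in suitable coordinates. Then $W$ is rich by Lemma \ref{susp} and Remark \ref{adj}.

So we may assume that $W$ has no quadratic part, or that $W=x_7^2-f(x_1,\dots,x_6)$ where $f$ has none. In Lemma \ref{restrict}, the constant $\xi W_1$ can be nonzero only if $W_1$ has a linear term. Hence $\Omega$ restricts to zero on every coordinate hyperplane. Having maximal weight, it comes from $\Theta(X^*)$, where $X^*$ is the part of $X$ in the torus.

Call $X_1$ a \emph{model} if it contains a finite cover of $X^*$ as an open subset. Then $\Omega$ gives a nonzero class in $\Theta(X_1)$. By Lemma \ref{transfer}, it suffices to find one model on which this class is rich.

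\subsection{Minimal frames}
Let $N=\ZZ^7+\ZZ q$, with standard vectors $e_j$. Call $v\in N$ \emph{effective} if the integer $v\cdot a$ is nonnegative for every exponent $a$ of $W$. The \emph{height} $|v|\in\ZZ$ is the sum of the coordinates of $v$.

\begin{lemma}\label{height}
A nonzero effective vector has positive height.
\end{lemma}

\begin{proof}
No variable is missing from $W$, so $v$ has a positive coordinate. Let $s$ be the minimum of $q_i/v_i$ over $v_i>0$, attained at $i=j$. Then $q=sv+\sum_{i\ne j}(q_i-sv_i)e_i$. In the monomial coordinates dual to $v$ and the $e_i$, $i\neq j$, the potential is a polynomial. The new weights are nonnegative with sum $2+s(1-|v|)$. Its hypersurface is a model, so this sum is at most $2$ by Remark \ref{fano}.
\end{proof}

A \emph{frame} is a linearly independent family $n_1,\dots,n_k$ of effective vectors of height $1$ such that $q=\sum q_i'n_i$ with all $q_i'>0$. The $e_j$ form a frame. To a frame we attach the polynomial and the finite group
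\[
\hat W(x,y)=\sum c_ax^a\prod y_i^{n_i\cdot a},\qquad G=\Big(N\cap\sum\QQ n_i\Big)\Big/\sum\ZZ n_i .
\]
The polynomial has weight $1$ in $y$ for the weights $q_i'$, whose sum is $2$. We view $G$ as a diagonal subgroup of $SL_k$. Let $J\in G$ be the class of $q$, and $d'$ its order. Choose a frame with $k$ minimal, and then with $|G|$ minimal.

\begin{lemma}\label{min}
A nonzero effective vector $v=\sum v_in_i$ with all $v_i<1$ has height at least $2$.
\end{lemma}

\begin{proof}
Otherwise $|v|=1$. Exchange $v$ for some $n_j$ as in the preceding proof, and drop the vectors whose coefficient becomes zero. Either $k$ decreases, or $|G|$ is multiplied by $v_j<1$.
\end{proof}

Every $y_i$ occurs in $\hat W$, since $-n_i$ is not effective. So $q_i'\le1$ and $k\ge2$, with $q'=(1,1)$ if $k=2$. If some $y_i$ occurs only linearly, then $n_i,\,q-n_i$ is a frame. So for $k>2$ the polynomial $\hat W$ has degree at least $2$ in each $y_i$, and $q_i'\le\frac12$.

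For $\gamma\in G$, let $z(\gamma)$ be the number of coordinates that it fixes. Its \emph{age} is the height of its representative with coordinates in $[0,1)$.

\begin{lemma}\label{fix}
Let $k>2$. No element of $G$ has age $1$. If $\gamma\ne J^{\pm1}$ then $k+z(\gamma)\ge8$. Either $q'=(\frac12^4)$, or $k\in\{6,7\}$ and $d'\in\{3,4,6\}$.
\end{lemma}

\begin{proof}
The first claim is immediate from Lemma \ref{min}. Let $\tilde\gamma$ be the representative with coordinates in $(0,1]$, and put $v_\gamma=\tilde\gamma-q$. Each $\tilde\gamma\cdot a$ is a positive integer, so $v_\gamma$ is effective. It is nonzero unless $\gamma=J$, its coordinates are $<1$, and
\[
|v_\gamma|+|v_{\gamma^{-1}}|=k+z(\gamma)-4 .
\]
Lemma \ref{min} gives the second claim. If $J=J^{-1}$ then $q'=(\frac12^4)$. Otherwise $k-4=|v_{J^{-1}}|\ge2$. A generator of $\langle J\rangle$ fixes no coordinate, so it equals $J^{\pm1}$. Hence $d'\in\{3,4,6\}$.
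\end{proof}

\subsection{The four cases}

\emph{The case $k=7$.} If $|G|<d$, then $\hat W(1,y)$ is a potential with denominator $d'<d$ that defines a model, and we use induction. Otherwise we may take the $e_j$ as the minimal frame. The square of each variable of weight $\frac12$ then occurs in $W$, so there is at most one such variable. The possible weights are $(\frac14^6,\frac12)$, $(\frac16^3,\frac13^3,\frac12)$ and $(\frac16^2,\frac13^5)$. In the last case $J^3$ has age $1$. Theorem \ref{double} covers the other two.

\medskip
\emph{The case $k=6$.} The weights are $(\frac14^4,\frac12^2)$ or $(\frac16^j,\frac13^{6-2j},\frac12^j)$. For $j=1$ the element $J^3$ has age $1$, and for $j=3$ so has $J^2$. This leaves the list \eqref{six}.

As $q$ is a positive combination of all the $e_j$, two of them, say $e_1$ and $e_2$, lie on opposite sides of the span of the frame. Write $m_1e_1+m_2e_2=\sum l_in_i$ with $m_1,m_2$ coprime and positive. Taking heights gives $\sum l_i=m_1+m_2$. Thus $\hat W(z_1,z_2,1,\dots,1,y)$ is a potential over $\PP^1$, and it defines a model. We claim that it is basic, so that Theorem \ref{basic} applies.

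Let $\gamma\in G$ be the class of $l$. If $\gamma\in\langle J\rangle$ we are in case (a). Otherwise each element of $\gamma\langle J\rangle$ fixes at least two coordinates. The $i$-th coordinate is fixed by $d'q_i'$ of these $d'$ elements or by none, and $\sum d'q_i'=2d'$. So every element of the coset fixes exactly two coordinates, and every coordinate is fixed by some element. For $d'=3$ this is case (c). For $d'=4,6$, the eigenvalues of $\gamma$ on the two variables of weight $\frac12$ are $\pm1$.

Suppose they are opposite. Then each element of the coset fixes exactly one of the other four variables. For $d'=4$ the eigenvalues on these are $1,i,-1,-i$, and $\gamma^2$ has age $1$. For $d'=6$ the variables of weight $\frac13$ account for two cosets of $\langle J^3\rangle$, and those of weight $\frac16$ for the third. The latter therefore have opposite eigenvalues, and $\gamma^3$ has age $1$. Both are impossible.

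So they are equal, and a coset of $\langle J^2\rangle$ fixes these two variables and no others. For $d'=6$ this is impossible, since that coset meets the coset of $\langle J^3\rangle$ fixing a variable of weight $\frac13$. For $d'=4$ the two remaining elements are as in case (b).

\medskip
In the last two cases, let $\mathbb G\subseteq\Gm^7$ be the torus spanned by the frame, and $S$ a complementary torus. Then $X_1=\{\hat W=0\}\subseteq S\times\PP^{k-1}$ is a model. Each $n_i$ acts on $dx$ with weight $1$.

\medskip
\emph{The case $k=4$.} Here $\pi:X_1\to S$ is a family of quadric surfaces over a three-dimensional torus. In the Leray spectral sequence, the type $(4,1)$ can only come from $H_c^3(R^2\pi_*\QQ)$, and it does not occur over a proper closed subset of $S$. As $S$ is rational, $R^2\pi_*\QQ$ is not generically constant. So the determinant $\Delta(x)$ of the quadratic form $\hat W$ is not a square, and $\Omega$ corresponds to a nonzero holomorphic $3$-form on a smooth projective model of the double cover $T=\{w^2=\Delta\}$ of $S$. The residue form $dx/w$ of $\{w^2=\Delta\}\subseteq\Aff^8$ is $\mathbb G$-invariant. So this $3$-form is rich by Proposition \ref{three} and Remark \ref{adj}. Over a generically finite cover of $T$ we can choose a line in the corresponding ruling. Lemma \ref{transfer}, applied to this family of lines, shows that $\Omega$ is rich.

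\medskip
\emph{The case $k=2$.} Here $\hat W=y_1f_1+y_2f_2$. The map $X_1\to S$ has fibre $\PP^1$ over $T=\{f_1=f_2=0\}$ and is an isomorphism elsewhere. As $S$ has Tate cohomology, $\Omega$ restricts on $T\times\PP^1$ to a nonzero class coming from the type $(3,0)$ part of $H_c^3(T)$. The form $dx/(f_1f_2)$ is $\mathbb G$-invariant. By Proposition \ref{three} and Remark \ref{adj}, it remains to show that $\{f_1=f_2=0\}\subseteq\Aff^7$ is a reduced complete intersection.

Let $\hat U=\{\hat W\ne0\}\subseteq\Aff^9$. Modulo $\mu_d$, its part $y_1y_2\ne0$ is $U\times\Gm^2$. So that part has $F^8H^9\ne0$, by \eqref{bound}. We add the divisors $y_2=0$ and $y_1=0$ in turn. The obstruction to extending a class lies in $F^7H^8$ of the divisor. On $y_2=0$ it is represented by a form $g\,dx\,dy_1/(y_1f_1)^2$, which we may take invariant under $q$ and $n_2$ acting on $x$. Invariance under $q$ makes $g$ independent of $x$. The form then has weight $1$ under $n_2$, so $g=0$. The other divisor is treated in the same way.

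Thus $F^8H^9(\hat U)\ne0$. Up to a constant, the only invariant top form with a double pole is $dx\,dy/\hat W^2$. By (P2), $\{\hat W=0\}$ is singular in codimension at least $4$ in $\Aff^9$. Its singular locus contains $\{f_1=f_2=y_1df_1+y_2df_2=0\}$. So $df_1\wedge df_2\ne0$ generically on each component of $\{f_1=f_2=0\}$, as required.

\medskip
This completes the induction, and we have proved:

\begin{theorem}\label{five}
Every potential of index $2$ over a point with $\Theta(X)\ne0$ is rich.
\end{theorem}

\section{Griffiths groups for Calabi-Yau categories and covers}\label{sec:cat}

Let $X=\{W=0\}$ be quasi-smooth of Calabi-Yau type, and $\mathcal X$ the associated smooth stack. By Orlov's theorem \cite{Or}, $\operatorname{D^b}(\operatorname{coh}\mathcal X)$ has a semi-orthogonal decomposition into $(r-1)d$ exceptional line bundles and the category $\mathcal A$ of graded matrix factorizations of $W$. The Serre functor of $\mathcal A$ is $(-(r-1)d)[2r+1]\cong[3]$. Following \cite{FIK}, let $\Griff(\mathcal A)$ be the space of classes from $\mathcal A$ in $K_0(\mathcal X)_\QQ$, modulo algebraic equivalence, whose Chern character vanishes. For a stack, the Chern character takes values in the cohomology of the inertia stack.

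\begin{proof}[Proof of Theorem \ref{main}]
The class $\Omega$ is rich by Remark \ref{adj} for threefolds, by Theorem \ref{five} for fivefolds, and by Theorem \ref{basic} for cubic sevenfolds. By Lemma \ref{transfer} it is rich on any resolution. This proves (1).

If $G$ fixes $\Omega$, then $\Omega$ descends to a rich class on $X/G$. Since $\Griff_r(X/G)=\Griff_r(X)^G$, this proves (2).

By Riemann-Roch \cite{EG}, $CH_*(X)$ is the direct summand of $K_0(\mathcal X)_\QQ$ belonging to the untwisted sector, compatibly with algebraic equivalence and with cycle classes. A homologically trivial class has zero Euler pairing with the exceptional objects, so it comes from $\mathcal A$. Hence $\Griff_r(X)$ embeds in $\Griff(\mathcal A)$, which proves (3).

Finally let $X_{2.3}=\{f_2=f_3=0\}$ be smooth. As in \cite{FIK}, the blow-up $\tilde Z$ of $\PP^7$ along $X_{2.3}$ resolves the cubic sevenfold $Z=\{f_3+wf_2=0\}$. It contracts the quadric $\{f_2=0\}$ to a point and is an isomorphism elsewhere. The quadric has no odd cohomology, so $H^7(Z)$ maps onto $H^7(\tilde Z)=H^5(X_{2.3})(-1)$. Thus $Z$ is of Calabi-Yau type, and (1) applies to $\Griff_3(\tilde Z)=\Griff_2(X_{2.3})$.
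\end{proof}

\begin{example}
Let $X_3$ be defined by a sum of three ternary cubics in separate variables. Let $X_4$ be defined by the sum of a quaternary quartic and the equation of a quartic curve in $\PP(1,1,2)$. In connection with categorical covers, \cite{FIK} conjectures that $\Griff(X_3)^{\ZZ_3\oplus\ZZ_3}$ and $\Griff(X_4)^{\ZZ_2}$ are infinitely generated for general such equations, where $\ZZ_j$ is the cyclic group of order $j$. These groups scale blocks of variables by roots of unity, with determinant $1$. So they fix $\omega/W^r$, and Theorem \ref{main}(2) proves the conjecture for every smooth member.
\end{example}

\begin{remark}
In index $3$, a minimal frame with one-dimensional base may involve an equation on the base, weights greater than $\frac12$, or more than two weights equal to $\frac12$. We have not verified the criterion in all these cases, which is why the $47$ other families of sevenfolds are left out. The question raised in \cite{FIK} for arbitrary saturated $3$-dimensional Calabi-Yau categories is also not settled here.
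\end{remark}

\end{document}
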